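\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{thm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{remark}\newtheorem*{rem}{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}\newcommand{\tk}{\tilde k}
\newcommand{\bU}{\bar U}\newcommand{\uth}{\underline\theta}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Si}{Si}\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A proof of the instability of flat space in a cavity\\ for the Einstein--Klein--Gordon system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A self-gravitating scalar field inside a reflecting sphere is a standard model for the instability of confined spacetimes. Perturbation theory suggests that arbitrarily small smooth data can collapse only when the linear spectrum is fully resonant. Okawa, Cardoso and Pani asked whether this is so, using as a test case a massive field, whose spectrum is dispersive.

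We show that it is not. For an infinite sequence of masses, there are spherically symmetric data for one real Klein--Gordon field, arbitrarily small in $C^\infty$, whose evolution contains a trapped sphere. For every mass, including Maliborski's massless model, we obtain the same conclusion for data small in a H\"older norm above scaling.

The proof uses two normal modes whose beat is locked to the round trip of a light ray. This creates an attracting null ray with an exponential blue-shift, which compresses a smooth seed by an arbitrarily large power of the amplitude. The compressed seed then collapses through its own gravity.
\end{abstract}

\section{Introduction}

We consider the Einstein--Klein--Gordon system in $3+1$ dimensions for a real scalar field of mass $m\ge0$,
\begin{equation}\label{EKG}
\mathrm{Ric}-\tfrac12Rg=2\,d\phi\otimes d\phi-(|\nabla\phi|_g^2+m^2\phi^2)g,\qquad \Box_g\phi=m^2\phi .
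\end{equation}
We assume spherical symmetry and confine the field to area radius $r\le1$ by the condition $\phi|_{r=1}=0$. The trivial solution is a solid cylinder in Minkowski space. Its linear perturbations do not decay. They oscillate with the frequencies
\begin{equation}\label{spec}
\omega_j=\sqrt{\pi^2j^2+m^2},\qquad j\ge1 .
\end{equation}

The model comes from the conjecture of Dafermos and Holzegel \cite{DH} that Anti-de~Sitter (AdS) spacetime is unstable to black hole formation. Bizo\'n and Rostworowski \cite{BR} observed this instability numerically for a scalar field. They attributed it to the fact that the spectrum of AdS is \emph{fully resonant}: all frequencies are commensurable. Maliborski \cite{M} found the same behaviour in the cavity with $m=0$, where \eqref{spec} is fully resonant too (see also \cite{KuM}).

Most confining geometries are not fully resonant, so it matters whether this property is needed. Dias, Horowitz, Marolf and Santos \cite{DHMS} argued from perturbation theory that an asymptotically resonant spectrum, such as \eqref{spec} with $m>0$, gives stability under sufficiently smooth perturbations. The simulations of Maliborski and Rostworowski \cite{MR} with a Neumann wall support this view. Okawa, Cardoso and Pani, on the other hand, simulated \eqref{EKG} with $m>0$ and saw no threshold amplitude. They left open the following problem \cite[\S I.A, question II]{OCP}.

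\medskip
\noindent\textbf{Question.} \emph{Is a fully resonant spectrum necessary for collapse at arbitrarily small amplitudes? In particular, can a massive field in a cavity collapse from arbitrarily small smooth data?}
\medskip

The closest rigorous results are due to Moschidis. He proved that AdS is unstable for null dust with an inner mirror \cite{Mo1} and for massless Vlasov matter \cite{Mo2}, with smallness measured in scale invariant norms of low regularity. He has also announced, in lectures, a low regularity analogue for a scalar field on AdS. In high Sobolev norms, Kehle and Moschidis \cite{KM} proved norm inflation for a model quasilinear equation on Schwarzschild--AdS. None of these results gives a trapped surface from data that are small in a high norm.

\subsection{The main result: collapse without a fully resonant spectrum}

\begin{thm}{1}[rough version]
Let $q\equiv-1\pmod{1155}$ be a sufficiently large prime, and let $m^2=\frac34\pi^2q(q+2)$. There are data for \eqref{EKG} in the cavity, arbitrarily close to the flat data in $C^\infty$, whose evolution contains a trapped sphere.
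\end{thm}

There are infinitely many such primes by Dirichlet's theorem. For these masses the spectrum is not fully resonant, so Theorem 1 answers the question. Part of the proof does not depend on the mass, and gives a second result.

\begin{thm}{2}[rough version]
For every $m\ge0$ there is $\beta>0$ such that the same conclusion holds with $r\phi$ small in $C^{1,\beta}$.
\end{thm}

Precise statements are in Section \ref{s:main}.

\begin{rem}
The area radius decreases along both future null cones of a trapped sphere. Such a sphere therefore lies in a black hole region, invisible from the wall. Our data are specially prepared, and we make no claim about generic data. We also do not decide stability in $C^\infty$ for masses other than those of Theorem 1.
\end{rem}

\subsection{Sketch of the proof and further discussion}

\emph{The attracting ray.} For the masses of Theorem 1, two frequencies differ by $\pi$. Their beat has period $2$, the time a radial light ray needs to return to the wall. We excite both modes with amplitude $\delta$. For a suitable ratio of the amplitudes, one ray attracts its neighbours at a rate $\gamma\approx\delta^2$. A narrow wave on this ray is compressed, and its derivative grows exponentially. In time $C\delta^{-2}\log(1/\delta)$ it gains any prescribed power of $\delta^{-1}$. This is why it may start small in any $C^K$ norm. An almost conserved quadratic form keeps the two modes intact meanwhile.

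\emph{First stage: the cascade.} The background controls the wave only until its amplitude is about $\delta$. To go further, we spread the seed over $O(\log(1/\delta))$ dyadic scales, all ahead of the attracting ray. After crossing the centre, the larger scales blue-shift the smaller ones, which are still ingoing. Let $A(s)$ be the squared amplitude at scale $e^{-s}$, summed over all passages through the centre. It obeys, roughly, $A'=A(A-2\alpha)$. We tune the size of the seed so that $A\approx\alpha\ll1$ on all its scales. At the smallest scale, the last passage then amplifies by a large power of $\delta^{-1}$.

\emph{Second stage: collapse.} A short pulse placed at that scale is harmless before the last passage. During the last passage it becomes large and traps a sphere.

\emph{Comparison with earlier work.} Three ideas come from \cite{Mo2}: a hierarchy of scales in which each amplifies the smaller ones, the resulting triangular recursion, and a final beam that collapses. There the scales are separated by towers of exponentials. Here they must fit in a polynomial range, and scalar waves develop tails, so the estimates are different. Trapping caused by a blue-shift goes back to Christodoulou \cite{C91,C99}. Exponential growth due to attracting characteristics is known for linear waves between moving mirrors \cite{LP}, and has been discussed for test fields around oscillating stars \cite{ICZ}. A resonant transport term generated by the solution itself drives the norm growth in \cite{MM}. Lemma \ref{l:form} adapts Nenciu's almost invariant projections \cite{Ne}.

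\subsection{Outline of the paper}

Sections \ref{s:sys} and \ref{s:ibvp} set up the equations, and Section \ref{s:main} states the results. Section \ref{s:bg} constructs the background and Section \ref{s:data} the data. Section \ref{s:apriori} contains the a priori estimates. The two stages are carried out in Sections \ref{s:first} and \ref{s:final}.

\section{The Einstein--Klein--Gordon system in spherical symmetry}\label{s:sys}

We use polar coordinates,
\[
g=-(1-\mu)n^2dt^2+(1-\mu)^{-1}dr^2+r^2g_{\mathbb S^2},\qquad n(t,1)=1,\qquad c:=(1-\mu)n .
\]
Let $\T$ be the interval $[-1,1]$ with its ends identified, and let $r=|x|$. Extend $\phi,n,\mu,c$ evenly in $x$, and set
\[
\psi=x\phi,\qquad U=\psi_x+c^{-1}\psi_t,\qquad \theta=U-\phi,\qquad e=\tfrac12\big(\theta(r)^2+\theta(-r)^2\big).
\]
Then $\phi$ is the mean of $U$ over $[-r,r]$, and $x\phi_x$ is the even part of $\theta$. The boundary condition says that $U$ is continuous on $\T$ and has mean zero. The constraints determine the metric from $U$:
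\begin{equation}\label{con}
n=\exp\Big(-\int_r^1\frac{e}{r'}\,dr'\Big),\qquad (r\mu)_r=(1-\mu)e+m^2\psi^2,\qquad (rc)_r=n(1-m^2\psi^2).
\end{equation}
In particular $\mu\ge0$, and
\begin{equation}\label{cder}
c_r=\frac{n(\mu-m^2\psi^2)}r,\qquad c_{rr}=\frac{n\big(e(1-m^2\psi^2)-2\mu\big)}{r^2}-2m^2n\psi\phi_r .
\end{equation}
The system \eqref{EKG} reduces to
\begin{equation}\label{evol}
U_t=\cF(U):=(cU)_x-c_x\phi-m^2n\psi .
\end{equation}

A \emph{ray} is a solution of $\dot X=-c(t,X)$ on $\T$. It represents an ingoing null ray when $X>0$ and an outgoing one when $X<0$. If rays are labelled by $a$ and $J=\partial_aX$, then $\partial_t\log J=-c_x$. With $D=\partial_t-c\partial_x$ we have
\begin{equation}\label{transp}
DU=c_x\theta-m^2n\psi,\qquad DU_x=2c_xU_x+\Sigma,\qquad \Sigma:=c_{xx}\theta-c_x\phi_x-m^2(n\psi)_x .
\end{equation}
Continuity of $U_t$ at the wall gives
\begin{equation}\label{wall}
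U_x(1)-U_x(-1)=-2\mu(1)U(1)/c(1).
\end{equation}

The total mass is $H=\frac12\mu(1)$. By \eqref{con}, its differential is $\frac12\int_0^1(c\,de+m^2n\,d\psi^2)\,dr$. Since $e=(r\phi_r)^2+U_{\rm odd}^2$, equation \eqref{evol} is the Hamiltonian system of $H$ in the canonical variables $(\psi,U_{\rm odd})$. The quadratic part of $\mu$ and the quartic part of $H$ are
\begin{equation}\label{H4}
\mu_2=\frac1r\int_0^r(e+m^2\psi^2)\,dr',\qquad H_4=-\frac12\int_0^1e\mu_2\,dr .
\end{equation}

\section{The initial-boundary value problem}\label{s:ibvp}

Call $U_0$ \emph{admissible} if it is Lipschitz on $\T$, has mean zero, and has $c>0$. Call it \emph{compatible} if, in addition, $U_0\in C^\infty[-1,1]$ and all time derivatives computed from \eqref{evol} agree at $x=\pm1$.

\begin{lem}\label{l:lwp}
Admissible data have a unique maximal Lipschitz solution, which is smooth if the data are compatible. It continues as long as $\|U\|_{C^\beta}$ stays bounded for some $\beta>0$ and $c$ stays bounded below. If data converge uniformly with bounded Lipschitz norms, then $U$ and $J$ converge uniformly on compact subintervals of the lifespan of the limit.
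\end{lem}

\begin{proof}
For Lipschitz $U$ we have $\theta=O(r)$. So $c_x$, $c_{xx}$ and $\Sigma$ are bounded on sets of bounded Lipschitz norm. On such sets $c$, $c_x$ and $c_x\theta-m^2n\psi$ are Lipschitz functions of $U$ for the supremum norm. The usual iteration along rays gives existence, uniqueness and propagation of smoothness.

Suppose $\|U\|_{C^\beta}$ is bounded, with $\beta\le\frac12$. Then $|\theta|\lesssim\min(r^\beta,r\|U_x\|_\infty)$, so
\[
|c_x|\lesssim r^{2\beta-1},\qquad|\Sigma|\lesssim r^{2\beta-1}(1+\|U_x\|_\infty).
\]
The integral of $r^{2\beta-1}$ along a ray is small over short times. By \eqref{transp} and \eqref{wall}, $1+\|U_x\|_\infty$ grows at most by a fixed factor on time intervals of a fixed length. This gives the continuation criterion. Interpolating between the supremum and Lipschitz norms then gives continuous dependence.
\end{proof}

\section{Statement of the main results}\label{s:main}

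We say that compatible data \emph{collapse by time $T$} if there is $t_\flat\le T$ with two properties. The solution is smooth on $[0,t_\flat]$, and the maximal globally hyperbolic development of the ball $\{t=t_\flat,\ r<1\}$ contains a trapped sphere.

\begin{thm}{1}[final version]
There is $q_0$ with the following property. Let $q\ge q_0$ be prime, $q\equiv-1\pmod{1155}$, and $m^2=\frac34\pi^2q(q+2)$. For every $K\ge1$ there is $C$ such that, for all sufficiently small $\delta>0$, some compatible data with
\[
\|U_0\|_{C^K[-1,1]}\le C\delta
\]
collapse by time $C\delta^{-2}\log(1/\delta)$.
\end{thm}

\begin{thm}{2}[final version]
For every $m\ge0$ there are $\beta>0$ and $C$ such that, for all sufficiently small $\delta>0$, some compatible data with $\|U_0\|_{C^\beta}+\|U_0\|_{BV}\le\delta^{1/4}$ collapse by time $C\delta^{-2}$.
\end{thm}

Letting $K\to\infty$ and $\delta\to0$ gives the rough version of Theorem 1. The $BV$ norm is the analogue of the scale invariant norm of \cite{C93}. We prove the two theorems together and call them Cases 1 and 2.

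\section{Auxiliary constructions: a background with an attracting ray}\label{s:bg}

This section concerns Case 1. In Case 2 we take $S=\emptyset$ and $\bU=0$ below. Lemmas \ref{l:quad} and \ref{l:form} remain valid, and the other lemmas are not needed.

\subsection{The spectrum}

Let $S=\{j\ge1:\omega_j\in\pi\mathbb Q\}$. It contains $j_\pm=\frac{q+1}2\pm1$, with frequencies $\omega_\pm=(q+1\pm\frac12)\pi$.

\begin{lem}\label{l:arith}
The set $S$ is finite, and $\omega_j>3\omega_+$ for $j\in S\setminus\{j_\pm\}$. If $j\notin S$ and $j'\ge1$, then $\omega_j+\omega_{j'}\notin\pi\mathbb Q$.
\end{lem}

\begin{proof}
If $j\in S$, then $s=2\omega_j/\pi$ is an integer and $(s-2j)(s+2j)=3q(q+2)$. So $S$ is finite. One of the two factors is $dq$ with $d\mid3(q+2)$. If $\omega_j\le3\omega_+$, then $dq<2s\le12q+18$, so $d\le12$. Since $q+2$ is prime to $2,3,5,7,11$, we get $d\in\{1,3\}$. These values give $j_\pm$. The last claim holds because a sum of two positive square roots of rationals is rational only if both are.
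\end{proof}

For $w$ of mean zero, define $\phi_w,\psi_w,\theta_w$ by the same linear formulas as for $U$. Write
\[
\psi_w=\sum_{j\ge1}\omega_j^{-1/2}(w_j+w_{-j})\sin\pi jx,\qquad w_{\rm odd}=\sum_{j\ge1}i\omega_j^{1/2}(w_j-w_{-j})\sin\pi jx .
\]
Then $\|w\|_{H^s}^2\approx\sum|j|^{2s+1}|w_j|^2$, and $w$ is real when $w_{-j}=\overline{w_j}$. The operator $L_0=\cF'(0)$ is diagonal with entries $i\omega_j$, where $\omega_{-j}=-\omega_j$. Put $\Pi w=(w_j)_{j\in S}\in\mathbb C^S$. Polynomials in $z\in\mathbb C^S$ will mean polynomials in $z$ and $\bar z$.

\subsection{An approximately invariant manifold}

\begin{lem}\label{l:man}
For every $M$ there are odd polynomial maps $\bU(z)$ and $Z(z)$ such that $\bU(z)$ is real, smooth on $[-1,1]$, continuous on $\T$ and of mean zero, and
\[
\Pi\bU(z)=z,\qquad \cF(\bU(z))=\bU'(z)Z(z)+O(|z|^M)\quad\text{in every }C^K[-1,1].
\]
The linear part of $\bU$ lies in the span of the modes $\pm S$. Up to $O(|z|^5)$, $Z$ is the Hamiltonian vector field of $H$ restricted to that span.
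\end{lem}

\begin{proof}
The map $\cF$ is odd and preserves $C^\infty[-1,1]$. It has mean zero when its argument is continuous on $\T$. Solve degree by degree. The coefficient of a monomial in $\bU$ must satisfy $(i\Omega-L_0)u=u'$, where $\Omega\in\pi\mathbb Q$ and $u'$ is smooth on $[-1,1]$ with mean zero. We choose the corresponding coefficient of $Z$ so that $u'$ has no components in $\pm S$. On the other modes $|\Omega-\omega_j|\gtrsim|j|$, so there is a solution $u\in H^1(\T)$. It is smooth on $[-1,1]$ because $L_0u=u_x-m^2\psi_u$. The cubic part of $\bU$ first affects $Z$ in degree five.
\end{proof}

Bars will denote quantities computed from $\bU(z)$. Thus $\bar\theta=O(|z|r)$ and $\bar c_x=O(|z|^2r)$. Let $L=L(z)=\cF'(\bU(z))$.

\begin{lem}\label{l:quad}
If $|z|$ is small and $\|w\|_{L^{20}}\le1$, then $\|\cF(\bU+w)-\cF(\bU)-Lw\|_{H^{-1}}\lesssim\|w\|_{L^{20}}^2$.
\end{lem}

\begin{proof}
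Let $\kappa=\|w\|_{L^{20}}$. Then $|\phi_w|\lesssim\kappa r^{-1/20}$. The change in $-\log n$ is a linear term of size $O(\kappa)$ plus a nonnegative quadratic term of size $O(\kappa^2r^{-1/10})$. By the last equation in \eqref{con}, the changes in $n$, $c$ and $xc_x$ are $O(\kappa r^{-1/10})$, with second order remainders $O(\kappa^2r^{-1/10})$. So the remainder in $\cF$ is the derivative of a function of $L^2$ norm $O(\kappa^2)$, plus an odd function of size $O(\kappa^2r^{-6/5})$. This suffices, because odd $H^1$ functions are $O(r^{1/2})$.
\end{proof}

\subsection{An almost conserved quadratic form}

\begin{lem}\label{l:form}
For small $|z|$ there are quadratic forms $\mathcal N_z$ such that $\mathcal N_z(w)\approx\|w\|_{H^{-1/2}}^2$ for real $w$ with $\Pi w=0$. If $\dot z=Z(z)+\zeta$ and $w_t=Lw-\bU'(z)\zeta+w^*$ with $|\zeta|\le1$, then
\[
\Big|\frac d{dt}\mathcal N_z(w)\Big|\lesssim\|w\|_{L^2}\big(\|w^*\|_{H^{-1}}+|z|^M\big)+\|w\|_{L^2}^2\big(|\zeta|+|z|^M\big).
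\]
\end{lem}

\begin{proof}
\emph{Structure of $L$.} Let $\chi$ be the even primitive of $w_{\rm odd}$ with mean zero. Then $\|w\|_{H^{-1}}\approx\|\psi_w\|_{L^2}+\|\chi\|_{L^2}$. The linearisation of $\log n$ is
\[
-2\int_r^1\Big(r'\bar\phi_r\,\partial_r\phi_w+\frac{\bU_{\rm odd}}{r'}\chi_r\Big)dr' .
\]
Integrate by parts, using $\phi_w(1)=\bU_{\rm odd}(1)=0$ and $\bar\phi_r=O(r)$. The result is bounded in $L^2$ by $\|w\|_{H^{-1}}$. By \eqref{con} and Hardy's inequality, the same holds for the linearisations of $c$ and $xc_x$. Since $\bar\theta/x$ and $\bar c_x/x$ are bounded,
\[
Lw=(\bar cw)_x+\mathcal Rw,\qquad \mathcal R:H^{-1}\to L^2\ \text{bounded}.
\]
Each Taylor coefficient of $L$ in $z$ has the same structure.

\emph{Two classes of matrices.} Let $\mathcal G_\pm$ be the classes with $\sum(|j|+|j'|)^{\pm1}|\Gamma_{jj'}|^2<\infty$. The class $\mathcal G_+$ consists of the operators that are Hilbert--Schmidt both $H^{-1}\to H^{-1/2}$ and $H^{-1/2}\to L^2$. So it is an algebra. The product of one of its elements with a coefficient of $L$, in either order, lies in $\mathcal G_-$. Elements of $\mathcal G_-$ are bounded $L^2\to H^{-1}$.

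Let $P_0$ be the projection onto the modes $j>0$, $j\notin S$. We claim that the coefficients of $[L,P_0]$ lie in $\mathcal G_-$. The entries of $\mathcal R$ are $|jj'|^{-1/2}$ times those of a bounded matrix, so $\mathcal R\in\mathcal G_-$. Since $\omega_j/\pi j=1+O(j^{-2})$, the projection $P_0$ differs from the projection onto positive Fourier frequencies by an element of $\mathcal G_+$. Finally, $\bar c$ is continuous and piecewise smooth. So the entries of $\partial_x\bar c$ between frequencies of opposite sign are $O(|jj'|^{1/2}(|j|+|j'|)^{-2})$. This proves the claim.

\emph{An almost invariant projection.} We construct a polynomial $P(z)$, with $P(0)=P_0$ and all other coefficients in $\mathcal G_+$, such that
\[
P^2=P\quad\text{and}\quad \mathcal E:=P'(z)Z-[L,P]=0\qquad\text{modulo degree }M.
\]
Suppose both hold below degree $d$. The degree $d$ part of $P^2-P$ commutes with $P_0$, and we remove it by choosing the diagonal blocks of $P$ in degree $d$. The product rule then gives $\mathcal E=P\mathcal E+\mathcal EP$ up to degree $d$. So the degree $d$ part of $\mathcal E$ is off-diagonal, and it lies in $\mathcal G_-$. To remove it we divide its entries by $\Omega-\omega_j+\omega_{j'}$. Here $\Omega\in\pi\mathbb Q$, and exactly one of $j,j'$ belongs to the range of $P_0$. By Lemma \ref{l:arith} these divisors never vanish, and hence they are $\gtrsim|j|+|j'|$ in size. The correction therefore lies in $\mathcal G_+$. It does not affect $P^2-P$ in degree $d$.

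Differentiating the identity of Lemma \ref{l:man} shows that $T=P\bU'$ satisfies $T'Z+TZ'=LT$ and $T=PT$ to high order. Its lowest nonzero coefficient would lie in the range of $P_0$ and be annihilated by some $i\Omega-L_0$. This is impossible. So $P\bU'=O(|z|^M)$, after using Lemma \ref{l:man} with a larger $M$.

\emph{Conclusion.} Let $\mathcal B(w,\tilde w)=\sum\operatorname{sgn}(j)w_j\overline{\tilde w_j}$. This is the Hermitian form associated with the symplectic form, and it pairs $L^2$ with $H^{-1}$. Since $\cF$ is Hamiltonian, $\operatorname{Re}\mathcal B(w,Lw)=0$. Set $\mathcal N_z(w)=\mathcal B(Pw,Pw)$. It is coercive because $P=P_0+O(|z|^2)$ on $H^{-1/2}$. The estimate follows from
\[
(Pw)_t=LPw+\mathcal Ew+(P'\zeta)w-P\bU'\zeta+Pw^* .\qedhere
\]
\end{proof}

\subsection{The attracting ray}

\begin{lem}\label{l:ray}
Let $q$ be large. For small $\delta$ there are $z_0$ with $|z_0|\approx\delta$ and $\gamma\approx\delta^2$ with the following property. Suppose $z(t)$ is defined on an interval $[0,T]$ with $T\le\delta^{-2}\log^2\delta$. Suppose that $z(0)-z_0$, $\dot z-Z(z)$ and at most one jump of $z$ are $O(\delta^{10})$. Then there are $x_i$, with $x_0=\frac12$ and $x_{i+1}-x_i=O(\delta^2)$, such that
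\begin{equation}\label{drift}
-\int_0^2(\bar c-1)(2i+t,x-t)\,dt=x_{i+1}-x_i+v_i(x-x_i)+O_{C^1}(\delta^3).
\end{equation}
Here $v_i(\xi)=-\gamma(\sin\pi\xi+\eta_i(\xi))$, with $\|\eta_i\|_{C^1(\T)}\le\frac1{100}$ and $\|\eta_i\|_{C^2}\lesssim1$.
\end{lem}

\begin{proof}
\emph{Step 1: the metric of two modes.} In this step constants do not depend on $q$, and $o(1)$ refers to $q\to\infty$. Let
\[
\phi=\sum_\pm a_\pm\phi_\pm\cos\vartheta_\pm,\qquad\phi_\pm=\frac{\sin\pi j_\pm r}r,\qquad E_\pm=\frac{a_\pm^2\omega_\pm^2}4,
\]
where $\dot\vartheta_\pm=\omega_\pm$. Put $\vartheta=\vartheta_+-\vartheta_-$ and $E=E_++E_-$, and assume $\frac12\le E_+/E_-\le2$. Set
\[
\varrho=E+2\sqrt{E_+E_-}\cos2\pi r\cos\vartheta .
\]
We have $\pi j_\pm/\omega_\pm=\frac12+O(q^{-1})$ and $|\phi|\lesssim\sqrt E/(1+qr)$. Expanding the products gives $e=\frac54\varrho$ and $m^2\psi^2=\frac34\varrho$, up to terms of three kinds:
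\begin{itemize}
\item terms of size $O(E/(1+qr))$;
\item terms $O(E)\cos lr$ with $l\approx q$;
\item terms with time dependence $\cos(\vartheta_a+\vartheta_b)$, $a,b\in\{\pm\}$, which cancel in $e+m^2\psi^2$.
\end{itemize}
Hence
\[
\mu_2=\frac2r\int_0^r\varrho\,dr'+O\Big(\frac{E\log(2+qr)}{1+qr}\Big).
\]
By \eqref{H4}, the average of $H_4$ over both phases is the quadratic form
\begin{equation}\label{Hbar}
\langle H_4\rangle=-\frac54E^2-\frac{5\Si(4\pi)}{8\pi}E_+E_-+o(1)E^2,\qquad \Si(x)=\int_0^x\frac{\sin t}t\,dt .
\end{equation}

Write the quadratic part of $c$ as $c_0(r)+c_1(r)\cos\vartheta+\sum c_{ab}(r)\cos(\vartheta_a+\vartheta_b)$. Then $\int_0^1c_0=O(E)$. By \eqref{cder},
\begin{align}
\int_0^1c_1'\sin\pi r\,dr&=2\sqrt{E_+E_-}\int_0^1\Big(\frac{\sin2\pi r}{\pi r^2}-\frac{3\cos2\pi r}{4r}\Big)\sin\pi r\,dr+o(E)\notag\\
&=\tfrac14\big(9\Si(3\pi)-\Si(\pi)\big)\sqrt{E_+E_-}+o(E).\label{beat}
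\end{align}
The constant is positive, since $\Si(3\pi)>1$ and $\Si(\pi)<2$.

The energy identity $\partial_t(r\mu_2)=2r^2\phi_t\phi_r$ determines the remaining terms. It shows that $c_{ab}'$ is a combination of $\phi_a\phi_b'$, $\phi_b\phi_a'$ and $m^2r\phi_a\phi_b$, with coefficients $O(E/q^2)$. On the whole line these are odd $L^2$ functions with Fourier transform supported in $|l|\le\pi(j_a+j_b)$. Since $\omega_a+\omega_b-\pi(j_a+j_b)\approx q$, their integrals against $\sin(\omega_a+\omega_b)r$ over $(0,\infty)$ vanish. One integration by parts on $(1,\infty)$ gives
\begin{equation}\label{sumf}
\int_0^1c_{ab}'\sin(\omega_a+\omega_b)r\,dr=O(E/q).
\end{equation}

The nonlinear shift of the beat frequency is $\varsigma=(\omega_+\partial_{E_+}-\omega_-\partial_{E_-})\langle H_4\rangle$. By \eqref{Hbar}, $\varsigma=\frac58\Si(4\pi)\,q(E_+-E_-)+o(q)E$. For large $q$, the intermediate value theorem gives a ratio $E_+/E_-\in[\frac12,2]$ with
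\begin{equation}\label{tune}
\varsigma=\pi\int_0^1c_0\,dr .
\end{equation}
Fix $q$ and this ratio. Let $z_0$ excite only the modes $j_\pm$, with $E=\delta^2$.

\emph{Step 2: the reduced flow.} A change of variables $z\mapsto z+O(|z|^3)$ removes the nonresonant cubic terms of $Z$. Let $z^\circ$ denote the components other than $j_\pm$. By Lemma \ref{l:arith}, the resonant part of $H_4$ has no terms linear in $z^\circ$. Its terms quadratic in $z^\circ$ have the form $z_j\bar z_{j'}$, so they conserve $|z^\circ|$. At $z^\circ=0$ it equals $\langle H_4\rangle$. Hence $\frac d{dt}|z^\circ|\lesssim\delta|z^\circ|^2+\delta^5$, and $|z^\circ|\lesssim\delta^3\log^2\delta$. It follows that $E_\pm$ are constant and $\dot\vartheta=\pi+\varsigma$, both up to $O(\delta^4\log^2\delta)$. Up to the same error, $\bar c-1$ is the quadratic expression of Step 1.

\emph{Step 3: one period.} All the frequencies $\pi$ and $\omega_a+\omega_b$ lie in $\pi\mathbb Z$. So the left side of \eqref{drift} equals
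\[
-2\int_0^1c_0\,dr+\frac2\pi\cos\big(\vartheta(2i)+\pi x\big)\int_0^1c_1'\sin\pi r\,dr
\]
plus three higher harmonics and $O_{C^1}(\delta^3)$. By \eqref{sumf}, those harmonics have $C^1$ norm $O(E/q)$. Put $x_i=\frac12-(\vartheta(2i)-2\pi i)/\pi$, and choose $z_0$ with $\vartheta(0)=0$. (The resulting $O(\delta^9)$ error in $x_0$ is absorbed.) Now \eqref{beat} and \eqref{tune} give \eqref{drift}.
\end{proof}

\section{Construction of the initial data and notation}\label{s:data}

\subsection{The hierarchy of parameters}

The mass is now fixed. We choose, in this order, large constants $B,C_0,C_1$, a small $\alpha>0$, the constants depending on $K$, and finally $\delta$. Implicit constants may depend on $m$ but not on these choices. Constants depending on $K$ or $M$ always come with a spare power of $\delta$. A positive function $F(t)$ is \emph{almost increasing} if $F(t')\lesssim F(t)$ for $t'\le t$, and similarly for almost decreasing. Set
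\[
\sigma=\tfrac1{100},\quad\tau=\tfrac1{30},\quad\ep=\delta^{40},\quad\ell=\delta^{10^6},\quad\ell_1=\ell^{1/2},\quad j_*=\lceil C_1\alpha^{-1}\log(1/\delta)\rceil,\quad s_*=Bj_* .
\]
The \emph{scale} of a label $a$ is $s=\log(\ell/|a|)$. For an amplitude $h>0$, define
\[
\fa(s)=\begin{cases}he^{\sigma s},&s\le0,\\ he^{-\alpha s},&0\le s\le s_*,\\ he^{-\alpha s_*-\sigma(s-s_*)},&s\ge s_* .\end{cases}
\]

\subsection{The initial data family}

Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $0\ne\chi_2\in C_c^\infty(1,2)$ satisfy $\int\chi_2e^{-s}ds=0$. The seed is $f=f_1+f_2$. It vanishes for $a\ge0$, and for $a<0$ it is given by
\[
f_1(a)=\fa(s)\chi_1(s)\chi_1(s_*-s)\sin s,\qquad f_2(a)=\delta^{-1}\fa(s_*)\chi_2(s-s_*).
\]
The part $f_1$ will drive the cascade. The part $f_2$ has mean zero and will collapse.

The amplitude $h$ ranges over $[h_-,h_+]$, and we follow $N$ passages through the centre.
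\begin{itemize}
\item In Case 1, $h_+=\delta^{C_2}$, $N=\lceil C_3\delta^{-2}\log(1/\delta)\rceil$ and $h_-=\delta^{C_4}$, with $C_2\ll C_3\ll C_4$. Since $\ell e^{-s_*}$ is comparable to a fixed power of $\delta$, we can choose $C_2$ so that $\|f\|_{C^K}\le\delta$.
\item In Case 2, $h_+=\delta^{1/2}$, $N=\lceil\delta^{-2}\rceil$ and $h_-=\delta^2$. Then $\|f\|_{C^\beta}+\|f\|_{BV}\le\delta^{1/3}$ for small $\beta$.
\end{itemize}
Choose $M$ so that the errors $O(\delta^M)$ of Section \ref{s:bg} are at most $(\ell h_-)^3$. The data are
\begin{equation}\label{data}
U_0(x)=\bU(z_0)(x)+f(x-\tfrac12)+f_0(x).
\end{equation}
Here $f_0$ is a correction which makes the data compatible. It is supported in $(\frac34,1]$, depends continuously on $h$, and has $C^K$ norm $O(\|f\|_{L^2}+\delta^M)$.

To construct $f_0$, note that the compatibility conditions determine the Taylor series of $U_0$ at $1$ from the one at $-1$ and from the number $c(1)$. By Lemma \ref{l:man}, $\bU(z_0)$ satisfies each of them up to $O(\delta^M)$. Given a trial value $c_*$ of $c(1)$, Borel's lemma and an interior bump give a correction $f_0$, smooth in $c_*$, with the required Taylor series and mean. The actual value of $c(1)$ is then a contraction in $c_*$, because the mass is quadratic in $U_0$. We take its fixed point. In Case 2 only the bump is needed.

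\subsection{Notational conventions}

Label rays by $X(0,a)=\frac12+a$. The \emph{marked ray} is $X_0(t)=X(t,0)$, and $\rho=|X_0|$. Its visits to the wall divide time into \emph{passes}. It crosses the centre at the time $t_i$ in pass $i$. At a point $x$, let $y$ and $\bar y$ be the distances in $\T$ from $X_0$ to $x$ and to $-x$. Put $R=r+\rho$, so that $R\approx r+y$.

Let $t_\flat$ be the time in pass $N$ at which $X_0=\frac12$. Put $a_\flat=-\ell e^{-s_*-1}$ and $J_\flat=J(t_\flat,a_\flat)$. Sections \ref{s:apriori} and \ref{s:first} concern a \emph{modified solution}, from which the pulse $f_2$ is removed for the last passage. It equals the true solution before $t_\flat$. At $t_\flat$ we subtract
\begin{equation}\label{cut}
J_\flat^{-1}f_2\big((x-X_0)/J_\flat\big)
\end{equation}
from $U$, and then continue with \eqref{evol}. From that time on, $f$ means $f_1$.

We decompose the modified solution as
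\[
U=\bU(z)+w,\qquad z=\Pi U,\qquad \zeta=\dot z-Z(z),\qquad Y=w_x .
\]
Let $J_1$ and $y_1$ be the values of $J$ and $y$ on the ray $a=-\ell_1$. The expected size of $w$ at distance $y$ from the marked ray is $k(t,y)$, defined by
\[
k=\frac{\fa(s)}{J(t,a)}\ \text{ on the ray }a\in[-\ell_1,0),\qquad k=\kappa(t)y^{-\sigma}\ \text{ for }y\ge y_1 .
\]
Here $\kappa$ is fixed by continuity. We write $k(t;s)$ for the value on the ray of scale $s$. To account for $f_2$, let $\tk=\fm k$. The weight is $\fm=\min(\delta^{-1},e^{\sigma(s-s_*/2)})$ if $s\ge s_*/2$ and $t<t_\flat$, and $\fm=1$ otherwise. Finally, let
\[
A(t,s)=\sum_{\text{passes}}\ \sup\{k(t';s)^2:\ t'\le t\text{ in that pass}\}.
\]

\section{First steps for the proof: a priori estimates}\label{s:apriori}

For a function $F$ write $[F]=F(X(t,a))-F(X(t,-a))$, and let $[f]=f(a)-f(-a)$.

\begin{prop}\label{p:apriori}
Suppose that the modified solution exists on $[0,T)$, that $t_N$ has not occurred before $T$, and that on this interval
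\begin{equation}\label{hyp}
A(t,s)\le2C_0\alpha\ \text{ for all }s,\qquad A(\min(t,t_\flat),s)\le2\delta^{20}\ \text{ for }s\ge s_*/2 .
\end{equation}
Then it extends beyond $T$, it has $\mu\le\frac12$, and the following hold.
\begin{enumerate}
\item[(a)] For $0<|a|\le\ell_1$: $\ |a|\,|J^2Y-f'(a)|+|J[w]-[f]|\le\sqrt\alpha\,\fa(s)$.
\item[(b)] For $|a|\ge\ell_1$: $|Y|\le k/y$, and $y$ and $J$ vary by a factor at most $2$ in each pass.
\item[(c)] $\|w\|_{H^{-1/2}}\le\ep^{60}\kappa$.
\item[(d)] $|\log(J(t,a)/J(t,a'))|\le\sqrt\alpha$ if $|a|,|a'|\le\ell_1$ have scales differing by at most $1$.
\item[(e)] For $0<|a|\le\ell_1$ and every pass,
\[
\int\big|c_x(X(t,a))-\mathbf 1_{\{\rho\ge|a|J\}}c_x(X_0)\big|\,dt\lesssim\sup\tk(t;s)^2+\ep .
\]
\item[(f)] $J(t,-\ell)\approx J_1(t)$, and $J_1$ is almost decreasing. In Case 1, $e^{-C\delta^2t}\lesssim J_1\lesssim e^{-\delta^2t/C}$. In Case 2, $J_1\approx1$.
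\end{enumerate}
\end{prop}

\begin{proof}
We assume (a)--(d) and improve them. Initially $w=f+O_{C^1}(\ell^{1/5}\kappa)$ and $\|w\|_{L^2}\lesssim\ell^{1/5}\kappa$, so they hold with room to spare.

\emph{Step 1: pointwise bounds.} By (d), $y\approx|a|J$ for $|a|\le\ell_1$. Moreover $k$ and $\tk$ vary slowly:
\begin{equation}\label{slow}
\tk(y)\lesssim\max(y/y',y'/y)^\tau\,\tk(y').
\end{equation}
By \eqref{hyp}, $\tk^2\lesssim C_0\alpha$ everywhere. Also $\kappa\le k(y_1)\lesssim(\ell/\ell_1)^{\sigma/2}\le\ep$.

By (a) and (b), $|Y|\lesssim\tk/y$. Integrate around the circle, avoiding $X_0$, and use that $w$ has mean zero. This gives $|w|\lesssim\kappa y^{-\tau}$. It also shows that the values of $w$ at the two points at distance $y\ge y_1$ from $X_0$ differ by $O(k(y))$. For $y\le y_1$ they differ by $O(\tk(y))$, by (a). Now $\theta_w(x)$ is the mean of $w(x)-w(x')$ over $|x'|\le r$. Considering $\rho\ge2r$ and $\rho\le2r$ separately, we obtain
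\begin{equation}\label{theta}
|\theta_w(x)|\lesssim V_0\,(R/y)^\tau,\qquad V_0:=\tk(R)\,r/R .
\end{equation}

Assumption (c) gives a second bound,
\begin{equation}\label{wsmall}
|w|\lesssim\ep\kappa y^{-1/10}.
\end{equation}
For $y\le\ep^{15}$ this follows from $|w|\lesssim\kappa y^{-\tau}$. For $y\ge\ep^{15}$, mollify at scale $\ep^{30}$. The mollified function is $O(\ep^{30}\kappa)$ by (c), and the remainder is $O(\ep^{30}\kappa y^{-1-\tau})$. Lemma \ref{l:quad} and \eqref{wsmall} give $|\zeta|\lesssim\ep\kappa+\delta^M$.

Define
\begin{gather*}
V=V_0\big((R/y)^\tau+(R/\bar y)^\tau\big),\qquad \cL=\ep\kappa\big(y^{-1/2}+\bar y^{-1/2}+r^{-1/2}\big),\\
\Theta=\min\big(V,\ \ep\kappa(y^{-1/10}+\bar y^{-1/10}+r^{-1/10})\big),\qquad\Theta_0=\min\big(V_0,\ \ep\kappa r^{-1/10}\big).
\end{gather*}
Then $|\theta_w(\pm x)|\lesssim\Theta$ and $|\phi_w|\lesssim\ep\kappa r^{-1/10}$. The quadratic mean of $\theta_w$ over $[-r,r]$ is $O(\Theta_0)$. Let $\Delta$ denote the difference from the background. Since $\bar\theta=O(r)$, we have $|\Delta e|\lesssim r\Theta+\Theta^2$. From \eqref{con} and \eqref{cder},
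\begin{equation}\label{metric}
\begin{aligned}
|\Delta\mu|&\lesssim\Theta_0^2+r\Theta_0+\ep\kappa r^{9/5},&|\Delta n|+|\Delta c|&\lesssim\ep\kappa r^{-1/5},\\
|\Delta c_x|&\lesssim c\,(\Theta_0^2/r+\Theta_0)+\ep\kappa r^{4/5},&|\Delta c_{xx}|&\lesssim c\,(\Theta^2/r^2+\Theta/r)+\cL .
\end{aligned}
\end{equation}
The first bound gives $\mu\le\frac12$, so $n\approx c$; this was used in the second line. Each dyadic interval contributes $O(C_0\alpha)$ to $\log n$. Hence
\begin{equation}\label{cbounds}
c(r)\gtrsim c(r')\gtrsim(r'/r)^{1/100}c(r)\ \text{ for }r'\le r,\qquad |c_x|\lesssim cV_0^2/r+r^{1/2}.
\end{equation}
In particular every pass lasts a time $\approx1$.

Subtract from \eqref{transp} the corresponding equations for $\bU(z(t))$:
\begin{align*}
Dw&=c_x\theta_w+W,\qquad W=\Delta c_x\,\bar\theta+\Delta c\,\bU_x-m^2\Delta(n\psi)-\bU'\zeta+O(\delta^M),\\
DY&=2c_xY+\Delta\Sigma+2\Delta c_x\,\bU_x+\Delta c\,\bU_{xx}-(\bU'\zeta)_x+O(\delta^M).
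\end{align*}
We use \eqref{metric}, the bound $|\phi_x|\lesssim1+\Theta/r$, and $\Theta^2/r\le\Theta^3/r^2+\Theta$. The remaining terms contain at most five of the weights in \eqref{wsmall}, so they are $O(\cL)$. The result is
\begin{equation}\label{source}
|DY-2c_xY|\lesssim cV^3/r^2+\cL,\qquad |W|+r|W_x|\lesssim\cL .
\end{equation}
By \eqref{wall}, the jump of $Y$ at the wall is $O(\ep\kappa y^{-1/10})$. In these last bounds we used $\delta^M\lesssim\kappa^3$. This follows from Step 3, which does not use them.

\emph{Step 2: integrals over a pass.} Along any ray with $a\ne0$, over any pass,
\begin{equation}\label{int}
\int c\,\frac y{R^2}\Big(\frac Ry\Big)^{1/2}\Big(1+\Big(\frac R{\bar y}\Big)^{1/2}\Big)dt\lesssim1,\qquad\int y^{1/2}\cL\,dt\lesssim\ep\kappa .
\end{equation}
Indeed, $c\,dt=|dx|$ and $R\approx r+y$. For $|a|\ge\ell_1$, $y$ is constant up to a factor $2$. For $|a|\le\ell_1$ we have $y\approx|a|J$ and $|d\log J/dx|\lesssim1+C_0\alpha/R$. So $R/y$ grows geometrically with dyadic $R\gg y$, and the first integral is dominated by the region $R\approx y$. The quantity $\bar y$ moves with speed $c(X)+c(X_0)$, so its singularities are integrable. The second bound follows in the same way from \eqref{cbounds}.

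\emph{Step 3: the rays $|a|\ge\ell_1$.} We claim that three integrals over a pass are $O(\ep)$:
\begin{itemize}
\item that of $|\Delta c|$ on $X$ or on $X_0$;
\item that of $|\Delta c_x|$ on $X$;
\item that of the mean of $|\Delta c_x|$ over the arc between $X$ and $X_0$.
\end{itemize}
By \eqref{metric}, only the term $cV_0^2/r$ needs comment. On $X$ it contributes $\int k(R)^2rR^{-2}dr\lesssim k(y)^2$, because $k$ decays beyond $y_1$. The same bound applies to its mean when $\rho\ge2y$. When $\rho\le2y$, the mean is $O(c(y)k(y)^2(y/\rho)^{2\tau}/y)$. We integrate this with $dt=d\rho/c(\rho)$ and \eqref{cbounds}, and again get $O(k(y)^2)$.

In Case 2 we conclude that $J=1+o(1)$ and $y=(1+o(1))|a|$, since $N\ep\ll1$.

In Case 1 apply Lemma \ref{l:ray}. Put $\xi=X(2i,a)-x_i$ and $\xi_0=X_0(2i)-x_i$. Over $[2i,2i+2]$, up to errors $O(\delta^3)$, the quantities $\xi$, $\log J$ and $\log y$ change by
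\[
v_i(\xi),\qquad v_i'(\xi),\qquad\frac{v_i(\xi)-v_i(\xi_0)}{\xi-\xi_0}.
\]
So $|\xi_0|\le\frac1{100}$ for all time. A ray goes through at most three phases. While it is within $\frac1{10}$ of $\xi=1$, $J$ increases and $y\approx1$. It then needs $O(\delta^{-2})$ periods to reach $|\xi|\le\frac1{10}$, during which $J$ and $y$ change by bounded factors. After that it stays there, and $y$ decays at a rate $\approx\delta^2$. In this last phase the increments of $\log J$, $\log y$ and $\log J_1$ differ by $O(\delta^2(y+y_1)+\delta^3)$, which has a bounded sum.

In both cases, therefore, $J/y$ and $y/J_1$ are almost increasing, and $J_1$ behaves as stated in (f). This also improves the second half of (b). Consequently the quantities
\begin{equation}\label{mono}
\kappa\approx h\ell^\sigma J_1^{\sigma-1},\qquad J^2k/y\approx h\ell^\sigma(J/y)^2(y/J_1)^{1-\sigma}
\end{equation}
are almost increasing. In particular $\kappa\gtrsim\ell h_-$. Also $y_1\lesssim\ell_1$, so $\kappa\lesssim\ell_1^\sigma=\ep^{125}$.

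\emph{Step 4: the weak norm.} We have $\|w\|_{L^{20}}\lesssim\kappa$. Lemmas \ref{l:quad} and \ref{l:form} give $|\frac d{dt}\mathcal N_z(w)|\lesssim\kappa^3$. The function \eqref{cut} has $L^2$ norm $O(\tk y^{1/2})=O(\ell^{1/5}\kappa)$. Since $\kappa$ is almost increasing, $\mathcal N_z(w)\lesssim(\ell^{1/5}+N\kappa)\kappa^2\ll\ep^{120}\kappa^2$. This improves (c).

\emph{Step 5: distortion.} Let $|a|\le\ell_1$. Where $\rho\gg y$, integrate $|c_{xx}|\lesssim cV^2/r^2+1+\cL$ over the arc from $X$ to $X_0$. This gives
\begin{equation}\label{cdiff}
|c_x(X)-c_x(X_0)|\lesssim c\,\tk(R)^2\frac y{R^2}\Big(\frac Ry\Big)^{2\tau}+y^{1/2}.
\end{equation}
The jump of $c_x$ at the wall adds a bounded term, but only for a time $O(y)$. Where $\rho\lesssim y$, estimate the two terms in (e) separately by \eqref{cbounds}. Now \eqref{slow} and \eqref{int} give (e).

For $a,a'$ as in (d), the two indicator functions in (e) differ only where $\rho\approx y$. That region also contributes $O(\sup\tk^2+\ep)$. Summing over passes,
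\begin{equation}\label{dist}
\Big|\log\frac{J(t,a)}{J(t,a')}\Big|\lesssim A(t,s)+\delta^{17}.
\end{equation}
This improves (d). For $s<0$ we have $A(t,s)\lesssim e^{\sigma s}A(t,0)$. Summing \eqref{dist} over these scales gives $J(t,-\ell)\approx J_1$, which completes (f).

\emph{Step 6: transport of the seed.} By \eqref{slow},
\[
\frac{V^3}{r^2}\lesssim\frac ky\,\fm^3k^2\,\frac y{R^2}\Big(\frac Ry\Big)^{6\tau}\Big(1+\Big(\frac R{\bar y}\Big)^{3\tau}\Big),\qquad\frac ky\gtrsim\kappa y^{-1/2}.
\]
So by \eqref{source} and \eqref{int}, in one pass $J^2Y$ changes by
\[
O\big(\sup(J^2k/y)\cdot(\sup\fm^3k^2+\ep)\big).
\]
For $|a|\ge\ell_1$ the last factor is $O(\ep)$, and \eqref{mono} improves (b). For $|a|\le\ell_1$ we have $J^2k/y\approx\fa/|a|$. By \eqref{hyp}, the total change is $O(C_0\alpha\,\fa/|a|)$.

For the second term in (a), we compute
\[
\frac d{dt}(J[w])=J\Big([c_x]\,\theta_w(X(t,-a))-c_x(X(t,a))[\phi_w]+[W]\Big).
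\]
Where $\rho\gg y$, use \eqref{cdiff} and \eqref{theta}, together with $|[\phi_w]|\lesssim\tk(R)(y/R)^{1-\tau}$ and $|[W]|\lesssim\ep\kappa y^{1/2}/R$. The bracket is then
\[
O\big(c\,\tk(y)^3\,yR^{-2}(R/y)^{1/2}+\tk(y)y^{1/3}/R\big).
\]
The wall again matters only for a time $O(y)$. Where $\rho\lesssim y$, the quantities $\theta_w$ and $[\phi_w]$ are $O(\tk(y))$, and we integrate $c_x$ and $W$ along each ray separately. Altogether $J[w]$ changes by $O(\fa\cdot(\sup\fm^3k^2+\ep))$ in a pass, and by $O(C_0\alpha\,\fa)$ in total.

It remains to consider the time $t_\flat$. By \eqref{hyp} and \eqref{dist}, for $|a|\approx|a_\flat|$ we have $J=J_\flat(1+O(\delta^{17}))$ and $X-X_0=aJ_\flat(1+O(\delta^{17}))$. So subtracting \eqref{cut} removes $f_2$ from both terms of (a), with an error $O(\delta^{16}\fa)$. The accompanying jump of $z$ changes $w$ by $O_{C^1}(\ell^{1/5}\kappa)$. Since $C_0\alpha\ll\sqrt\alpha$, this improves (a).

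Finally, $\fa$ decays at the rate $\sigma$ beyond $s_*$. So (a) and (d) bound a H\"older norm of $U$ uniformly on $[0,T)$, by a constant depending on $\delta$. Lemma \ref{l:lwp} extends the solution.
\end{proof}

\section{The first stage of the instability}\label{s:first}

Suppose that the modified solution exists up to $t_N$ and satisfies \eqref{hyp}. For $1\le i\le N$ and $0\le j\le j_*$, put
\[
b_{i,j}=k(t_i;jB)^2,\qquad A_j=\sum_{i\le N}b_{i,j},\qquad A_j'=\sum_{i<N}b_{i,j}.
\]
By \eqref{cder} and $\mu\ge0$, $J$ is almost decreasing while a ray is ingoing and almost increasing while it is outgoing. By (e), it hardly changes between the ray's own crossing of the centre and $t_i$. So the supremum of $k(t;s)$ over pass $i$ is $\approx k(t_i;s)$. In pass $N$ before $t_\flat$, we have $k(t;s)\lesssim k(t_{N-1};s)$. We take $B\sqrt\alpha\le1$. Then (d) gives
\begin{equation}\label{compare}
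A(t_N,s)\approx A_j,\qquad A(t_\flat,s)\lesssim A_j'\qquad\text{for }s\in[0,s_*],\ |s-jB|\le B.
\end{equation}
Both quantities decay as $s$ leaves $[0,s_*]$.

\begin{lem}\label{l:ric}
If $B$ is large, there is $C_B$ such that, for $0\le j<j_*$,
\begin{equation}\label{ric}
A_j-\delta^{10}\le\log\frac{A_{j+1}}{A_j}+2\alpha B\le C_BA_j+\delta^{10}.
\end{equation}
Moreover $A_j'\lesssim Ne^{-\alpha j/C_B}$ for $0\le j\le j_*$.
\end{lem}

\begin{proof}
Let $a=-\ell e^{-jB}$ and $a'=e^{-B}a$, and set $t_0=0$ and $b_{0,j}=0$. By the definition of $k$,
\begin{equation}\label{rec}
b_{i,j+1}=b_{i,j}\exp\Big(-2\alpha B+2\sum_{i'\le i}g_{i'}\Big),\qquad g_i=\int_{t_{i-1}}^{t_i}\big(c_x(X(t,a'))-c_x(X(t,a))\big)dt .
\end{equation}
Below we omit errors whose sum over $i$ is $O(\delta^{15})$. By \eqref{hyp}, these include all terms with $\fm>1$.

By (e), up to $O(b_{i,j}+b_{i-1,j})$, the number $g_i$ is the integral of $c_x(X_0)$ over the times when $|a'|J(t,a')\le\rho\le|a|J(t,a)$. There is an outgoing range of such times just after $t_{i-1}$, and an ingoing range just before $t_i$. Each has length $B+O(1)$ in $\log\rho$. On them
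\[
c_x(X_0)\,dt=\pm\frac{\mu-m^2\psi^2}{1-\mu}\,\frac{|d\rho|}\rho,
\]
with the plus sign on the ingoing range. Since $\rho\lesssim\ell$, the term $m^2\psi^2$ and the background are among the omitted errors. By \eqref{con}, $\mu$ is then comparable to the mean of $\theta_w^2$ over $[-\rho,\rho]$.

\emph{The ingoing range.} Here $k(t,\rho)^2\approx b_{i,j}$, and \eqref{theta} gives $\mu\lesssim b_{i,j}$. For the lower bound, discard a range of length $O(1)$ in $\log\rho$. Then $(\rho/2,\rho)$ contains an interval of length $\approx\rho$ whose labels have $1\le s\le s_*-1$ and $\cos s\ge\frac12$. On it $Y$ has one sign and $|Y|\approx k/\rho$, by (a). But
\[
Y=\partial_x\theta_w+\frac{\theta_w(x)+\theta_w(-x)}{2x}.
\]
Testing against a bump on that interval shows that the mean of $\theta_w^2$ is $\gtrsim k^2$. So $\mu\approx b_{i,j}$.

\emph{The outgoing range.} Here $(-\rho,\rho)$ consists of rays with positive labels, where $f=0$. By (a), $|Y|\lesssim\sqrt\alpha\,k/y$ on it. So $\mu\lesssim\alpha b_{i-1,j}$.

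We conclude, with constants independent of $B$, that
\[
(B/C-C)b_{i,j}-Cb_{i-1,j}\le g_i\le CB(b_{i,j}+b_{i-1,j}).
\]
By (f), $b_{i,0}\lesssim b_{i',0}$ for $i\le i'$. As long as this holds at level $j$, a large fixed $B$ gives
\begin{equation}\label{gi}
b_{i,j}\le g_i\lesssim Bb_{i,j}.
\end{equation}
Then \eqref{rec} shows that $b_{i,j}/b_{i',j}$ grows by a factor at most $1+O(\delta^{15})$ in one step. So \eqref{gi} holds for all $j<j_*$.

The mean of $\sum_{i'\le i}b_{i',j}$ with weights $b_{i,j}/A_j$ lies between $A_j/2$ and $A_j$. Summing \eqref{rec} over $i$ and using Jensen's inequality gives \eqref{ric}.

For the last claim let $Q_j=A_j'/b_{N,j}$, so that $Q_0\lesssim N$. By \eqref{rec}, $Q_{j+1}/Q_j$ is the mean of $\exp(-2\sum_{i<i'\le N}g_{i'})$ over $i<N$, with weights $b_{i,j}/A_j'$. The corresponding mean of $\sum_{i<i'\le N}b_{i',j}$ is
\[
b_{N,j}+\frac{(A_j')^2-\sum_{i<N}b_{i,j}^2}{2A_j'}\ge b_{N,j}+\frac12\max(0,A_j'-Cb_{N,j})\gtrsim A_j .
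\]
The exponents are small, so $\log(Q_{j+1}/Q_j)\le-A_j/C+\delta^{10}$. Thus $Q_j$ decays exponentially as long as $A_j\ge\alpha B/C_B$. Once this fails, \eqref{ric} shows that $A_j$ itself decays by a factor $e^{-\alpha B/2}$ at every later step. Since $A_j'\le Q_jA_j$, the claim follows after enlarging $C_B$.
\end{proof}

\begin{prop}\label{p:shoot}
For some $h\in[h_-,h_+]$, the modified solution exists up to $t_N$, satisfies \eqref{hyp}, and has $b_{N,j_*}\ge\alpha$.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of $h$ for which the modified solution exists up to $t_N$ and satisfies \eqref{hyp} without the factors $2$. It is closed, by Lemma \ref{l:lwp} and Proposition \ref{p:apriori}.

We have $h_+\notin\mathcal S$. Otherwise (f) and the choice of $N$ would give $A(t_N,0)\gtrsim1$.

We have $h_-\in\mathcal S$. Indeed, as long as \eqref{hyp} holds, (f) gives $A(t,0)\lesssim Nh_-^2/J_1^2\le\delta$. By \eqref{dist},
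\[
A(t,s+1)\le A(t,s)\exp\big(-2\alpha+CA(t,s)+C\delta^{17}\big).
\]
So $A(t,s)\lesssim\delta e^{-\alpha s}$ for $s\ge0$. For large $C_1$ this is much better than \eqref{hyp}. The function $A$ is continuous in $t$, except that it may double when a new pass begins. So the solution reaches $t_N$ with these bounds.

Let $h$ be the largest number with $[h_-,h]\subset\mathcal S$. By continuous dependence, one of the two bounds defining $\mathcal S$ is attained at $h$. It is not the second. For large $C_1$, Lemma \ref{l:ric} gives $A_j'\le\delta^{30}$ for $j\ge j_*/2-1$, and \eqref{compare} applies. Hence $\sup_sA(t_N,s)=C_0\alpha$. If $C_0/B$ is large, \eqref{compare} gives $A_j\ge3\alpha B$ for some $j$. By \eqref{ric} this persists up to $j_*$. Therefore $b_{N,j_*}\ge3\alpha B-\delta^{30}\ge\alpha$.
\end{proof}

\section{The final stage of the instability: formation of a trapped sphere}\label{s:final}

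Fix $h$ as in Proposition \ref{p:shoot}. The data \eqref{data} are as small as claimed, and $t_\flat\lesssim N$. It remains to find a trapped sphere in the development of the \emph{true} solution at time $t_\flat$.

\subsection{The characteristic data}

In double null coordinates, let
\[
\nu=r_u<0,\qquad\lambda=r_v,\qquad G=\frac{\lambda}{1-\mu},\qquad F=r\phi_v,\qquad\uth=\frac{r\phi_u}\nu .
\]
The metric is $4G\nu\,du\,dv+r^2g_{\mathbb S^2}$. In the polar region $F=\lambda\theta(r)$ and $\uth=\theta(-r)$. The equations are
\begin{gather}
\begin{aligned}
\partial_v\log|\nu|&=G(\mu-m^2\psi^2)/r,&\quad\partial_v\uth&=-F/r+m^2G\psi-\uth\,\partial_v\log|\nu|,\\
\partial_v(r\mu)&=F^2/G+m^2\psi^2\lambda,&\partial_v\psi&=F+\lambda\psi/r,
\end{aligned}\label{veq}\\
\partial_u\log G=\nu\uth^2/r,\qquad\partial_uF=\nu\big(m^2G\psi-\lambda\uth/r\big).\label{ueq}
\end{gather}
Put $J_*=J(t_N,a_\flat)$ and $p=\delta^{-1}\fa(s_*)/J_*$. By Proposition \ref{p:shoot} and \eqref{hyp}, $\delta^{-1/2}\le p\le\delta^{-1}$.

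Let $\{u=u_0\}$ be the outgoing null segment which crosses the rays $a_\flat\le a\le a_\flat/e$ and ends at time $t_\flat$. Parametrise it by $v\in[0,v_1]$ so that $G\equiv J_\flat/J_*$ on it. Then $v_1\approx|a_\flat|J_*\le p^{-100}$.

The cone $v=0$ is the ray $a_\flat$. It lies in the domain of dependence of a ball on which \eqref{cut} vanishes. So on this cone the true solution agrees with the modified one. Along it $\lambda$ is a constant multiple of $J$, so $G\approx J/J_*$. By (e), $J\approx J_*$ once $r\le v_1$. For larger $r$ we have $|d\log J/d\log r|\lesssim C_0\alpha$. Put $\varpi=r(u,0)/v_1$. Using \eqref{theta}, we obtain
\begin{equation}\label{cone}
|\uth|,|\psi|\le1,\qquad1\lesssim G\lesssim\varpi^{1/20},\qquad|F|\lesssim\varpi^{1/20}\qquad\text{on }v=0,\ \varpi\ge1 .
\end{equation}

Write $\osc F=F(u,v)-F(u,0)$, and similarly for other quantities. On the initial segment $J=J_\flat(1+O(\delta^{17}))$. Integrating (a) shows that $\osc\theta=(f_2(a)+O(\fa(s_*)))/J_\flat$. The variations of $\phi$, $\mu$, $\bU$ and $t$ along the segment contribute only $O(v_1^{1/2})$ to $\osc F$. Hence
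\begin{equation}\label{pulse}
|\osc F|\lesssim p,\qquad\int_0^{v_1}(\osc F)^2dv\gtrsim p^2v_1\qquad\text{on }u=u_0 .
\end{equation}

\subsection{Completion of the proof of Theorems 1 and 2}

Consider the rectangle $0\le v\le v_1$, $u\ge u_0$, $\varpi\ge p^{5/4}$. Suppose, for a contradiction, that the development contains no trapped sphere. Then $0\le\mu\le1$ and $0\le\lambda\le G$ on the part of the rectangle where the solution exists. The estimates below control $r^{-1}$, $G^{\pm1}$, $\nu^{\pm1}$ and the first derivatives of $r$ and $\phi$. By local existence for the characteristic problem, they also show that this part is the whole rectangle.

\emph{The region $\varpi\ge p^{10}$.} We make the bootstrap assumptions that $|F|\le C\varpi^{1/10}$ and $|\uth|,|\psi|\le2$, and that $G$ and $r$ are within a factor $2$ of their values on $v=0$. Integrating \eqref{veq} and $r_v=\lambda$ shows that the oscillations of $\log r$, $\log|\nu|$, $\uth$, $\psi$ and $\mu$ are $O(\varpi^{-4/5})$. Subtract from \eqref{ueq} its value on $v=0$, and integrate in $u$. This gives
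\[
|\osc\log G|\lesssim\varpi^{-4/5},\qquad\big|\osc F-\osc F|_{u=u_0}\big|\lesssim\varpi^{-3/4}.
\]
With \eqref{cone} and \eqref{pulse}, these bounds improve the assumptions. At $\varpi=p^{10}$ they give
\begin{equation}\label{mid}
G\lesssim p^{1/2},\qquad|F|\lesssim p,\qquad\int_0^{v_1}F^2dv\gtrsim p^2v_1 .
\end{equation}

\emph{The region $p^{5/4}\le\varpi\le p^{10}$.} By \eqref{ueq}, $G$ decreases in $u$, so $G\lesssim p^{1/2}$. We now assume $|F|\le Cp$ and $|\uth|,|\psi|\le2$. By \eqref{veq}, the oscillations of $\log r$, $\log|\nu|$, $\uth$ and $\psi$ are $O(p^{-1/4})$. By \eqref{ueq}, $F$ changes by $O(p^{1/2}\log p)$ along each ingoing ray. The assumptions are improved, and \eqref{mid} holds throughout the region.

At $\varpi=p^{5/4}$ and $v=v_1$, the equation for $r\mu$ now gives
\[
\mu\ge\frac1r\int_0^{v_1}\frac{F^2}G\,dv\gtrsim\frac{p^{3/2}v_1}{p^{5/4}v_1}=p^{1/4}.
\]
For small $\delta$ this contradicts $\mu\le1$. So the development contains a trapped sphere, and Theorems 1 and 2 are proved.\qed

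\begin{thebibliography}{99}
\bibitem{BR} P. Bizo\'n and A. Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys. Rev. Lett. 107 (2011), 031102.
\bibitem{C91} D. Christodoulou, \emph{The formation of black holes and singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl. Math. 44 (1991).
\bibitem{C93} D. Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. 46 (1993).
\bibitem{C99} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999).
\bibitem{DH} M. Dafermos and G. Holzegel, \emph{Dynamic instability of solitons in $4+1$ dimensional gravity with negative cosmological constant}, manuscript, 2006.
\bibitem{DHMS} \'O. Dias, G. Horowitz, D. Marolf and J. Santos, \emph{On the nonlinear stability of asymptotically anti-de Sitter solutions}, Class. Quantum Grav. 29 (2012), 235019.
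\bibitem{ICZ} T. Ikeda, V. Cardoso and M. Zilh\~ao, \emph{Instabilities of scalar fields around oscillating stars}, arXiv:2110.06937.
\bibitem{KM} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes}, arXiv:2604.12118.
\bibitem{KuM} J. Kurzweil and M. Maliborski, \emph{Resonant dynamics and the instability of the box Minkowski model}, arXiv:2209.05608.
\bibitem{LP} R. de la Llave and N. Petrov, \emph{Theory of circle maps and the problem of one-dimensional optical resonator with a periodically moving wall}, arXiv:physics/9810016.
\bibitem{M} M. Maliborski, \emph{Instability of flat space enclosed in a cavity}, Phys. Rev. Lett. 109 (2012), 221101.
\bibitem{MR} M. Maliborski and A. Rostworowski, \emph{What drives AdS unstable?}, arXiv:1403.5434.
\bibitem{MM} A. Maspero and F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, preprint, 2024.
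\bibitem{Mo1} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--null dust system with an inner mirror}, Anal. PDE 13 (2020), 1671--1754.
\bibitem{Mo2} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein--massless Vlasov system}, Invent. Math. 231 (2023); arXiv:1812.04268.
\bibitem{Ne} G. Nenciu, \emph{Linear adiabatic theory. Exponential estimates}, Comm. Math. Phys. 152 (1993).
\bibitem{OCP} H. Okawa, V. Cardoso and P. Pani, \emph{On the nonlinear instability of confined geometries}, arXiv:1409.0533.
\end{thebibliography}
\end{document}
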